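\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{tikz}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks,allcolors=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\Aop}{\mathbb A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
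\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sR}{\mathscr R}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}\,#1\,\mathclose{:}}

\title[Three-dimensional Gibbs dynamics]{Three-dimensional Gibbs Dynamics for the Cubic Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gibbs measure is known to be invariant for the defocusing cubic nonlinear Schr\"odinger (NLS) equation on the torus in dimensions one and two. In dimension three it is the complex $\Phi^4_3$ measure. There the problem is critical for the probabilistic scaling, and the renormalized nonlinearity has divergent variance at each fixed time, so that even the existence of solutions has been open. We prove that the Galerkin approximations started from their Gibbs measures are tight, for every coupling constant. Each limit is a global solution of the renormalized equation in the sense of space-time distributions, and its law at every time is the Gibbs measure. The same holds for the one-dimensional MMT (Majda, McLaughlin, and Tabak) model with dispersion $|k|^\sigma$, in a range of $\sigma$ that extends below the critical value $\frac23$. One cancellation in the proof resembles the summation of twisted Feynman diagrams used in one-dimensional wave kinetic theory. We do not prove uniqueness.
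\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gibbs measure of a Hamiltonian wave system describes its thermal equilibrium, and Liouville's theorem suggests that the flow preserves it. To make this rigorous, one has to solve the equation for data drawn from the measure, and these data become rougher as the dimension grows. For the defocusing cubic Schr\"odinger equation on $\T^d$, Bourgain did so for $d=1$ and $d=2$ \cite{B94,B96}. The case $d=3$, where the Gibbs measure is the $\Phi^4_3$ measure of constructive field theory, has remained open; see \cite[Section 3.2]{DNY4}.

Both standard methods break down in this case. Perturbative constructions fail because the problem is \textit{critical for the probabilistic scaling}: in the language of wave turbulence, a unit of time is comparable to the \textit{kinetic time} of every frequency scale at once. Compactness arguments fail because the nonlinearity, even after renormalization, is not bounded at a fixed time.

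Here we construct global solutions that preserve the measure. We consider
\begin{equation}\label{eq-main}
i\partial_t u=(1+|\nabla|^\sigma)u+\lambda|u|^2u-\infty\cdot u,\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{equation}
with $\lambda>0$, in two settings: the cubic NLS, where $d=3$ and $\sigma=2$, and the MMT model, where $d=1$ and $\sigma<1$. The dispersion relation and the equilibrium (Rayleigh--Jeans) spectrum are
\begin{equation}
\omega(k):=1+|k|^\sigma,\qquad n(k):=\frac1{\omega(k)}.
\end{equation}
The probabilistic scaling is critical when $\sigma=\frac{2d}3$ and supercritical when $\sigma<\frac{2d}3$.

\subsection{Statement of the main result}
We give $\T^d$ its normalized measure, write $u=\sum_ku_ke^{ik\cdot x}$, and identify functions on $\Z^d$ with Fourier multipliers. For an even, finitely supported $\chi:\Z^d\to[0,1]$, set
\begin{equation}
a_\chi:=\sum_k\chi(k)^2n(k),\qquad S_\chi:=\sum_{k_1-k_2+k_3=0}\ \prod_{i=1}^3\chi(k_i)n(k_i),
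\end{equation}
and define the \textit{renormalized nonlinearity}
\begin{equation}\label{REN}\tag{REN}
\cN_\chi(u):=\lambda\big(|\chi u|^2-2a_\chi\big)\chi u+2\lambda^2S_\chi\,\chi u.
\end{equation}
Let $P_L$ be the indicator function of the cube $|k|_\infty\le L^{3/d}$, which contains about $L^3$ modes in both settings. When $\chi=P_L$ we write $a_L$, $S_L$ and $\cN_L$. For the NLS, $a_L\sim L$ and $S_L\sim\log L$ are the two usual counterterms of the $\Phi^4_3$ theory.

For dyadic $N$, define on the range of $P_N$
\begin{equation}\label{GIB}\tag{GIB}
\begin{gathered}
V_N(u):=\int_{\T^d}\frac\lambda2\big(|u|^4-4a_N|u|^2+2a_N^2\big)+2\lambda^2S_N|u|^2\diff x,\\
H_N(u):=\sum_k\omega(k)|u_k|^2+V_N(u),\qquad \diff\rho_N:=\mathcal Z_N^{-1}e^{-H_N(u)}\diff u.
\end{gathered}
\end{equation}
By a \textit{Gibbs measure} we mean a weak limit point of the probability measures $\rho_N$. Let $u^N$ solve
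\begin{equation}\label{GAL}\tag{GAL}
i\partial_tu^N=\omega u^N+P_N\cN_N(u^N),\qquad u^N(0)\sim\rho_N.
\end{equation}
This is the finite-dimensional Hamiltonian system $i\dot u_k=\partial H_N/\partial\overline{u_k}$. Hence $u^N$ is global and is a stationary process.

A \textit{regularization} is a sequence $\chi_R(k)=\varphi(k/R)$, $R\in\mathbb N$. Here $\varphi:\R^d\to[0,1]$ is even, compactly supported, equal to $1$ near the origin, and either Lipschitz or the indicator function of a convex set.

\begin{theorem}[NLS]\label{thm-nls}
Let $d=3$, $\sigma=2$ and $\lambda>0$. For every $s<-\frac12$, the laws of the processes $u^N$ are tight in $C(\R;H^s(\T^d))$. Let $u$ be the limit in law of a subsequence, and let $\rho$ be the corresponding Gibbs measure. Then:
\begin{enumerate}
\item The process $u$ is stationary, and $u(t)$ has law $\rho$ for every $t\in\R$.
\item For every regularization, $\cN_{\chi_R}(u)$ converges almost surely in $\mathcal D'(\R\times\T^d)$ as $R\to\infty$. The limit $\cN(u)$ does not depend on the regularization, and
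\begin{equation}\label{eq-limit}
i\partial_tu=(1+|\nabla|^\sigma)u+\cN(u).
\end{equation}
\item Almost surely, each mode $t\mapsto u_k(t)$ is locally $\gamma$-H\"older for every $\gamma<1$.
\end{enumerate}
Every Gibbs measure arises in this way. In particular, almost every initial datum with respect to it admits a global solution of \eqref{eq-limit}.
\end{theorem}

\begin{theorem}[MMT]\label{thm-mmt}
There is $\sigma_0<\frac23$ such that, for $d=1$, $\sigma_0<\sigma<1$ and $\lambda>0$, the conclusions of Theorem \ref{thm-nls} hold, with $\gamma=\frac34$ in (3).
\end{theorem}

We add some remarks on these statements.

\begin{itemize}
\item Theorem \ref{thm-nls} settles the existence of invariant dynamics, in the sense of \cite{AC,BTT,OT}. It does not settle uniqueness. We prove neither that the whole sequence $u^N$ converges nor that $u$ is a function of $u(0)$. The stronger form of the problem, which asks for a flow map, remains open.

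\item The equation contains only the counterterms of the measure. The high frequencies might have left behind a further frequency shift, a damping or a noise. By (2) no additional term appears, and by (3) the limit $\cN(u)$ hides no Brownian component.

\item Theorem \ref{thm-mmt} is of interest mainly for $\sigma\le\frac23$. It shows that invariant dynamics can exist in the supercritical regime, where the kinetic time of the high frequencies tends to zero. We have not optimized $\sigma_0$.

\item We do not use uniqueness of the limit of $\rho_N$, since the theorems apply to every limit point. For the real field with a smooth cutoff, uniqueness is proved in \cite{BG1}.
\end{itemize}

\subsection{Background literature}
The study of Gibbs measures for the NLS begins with Lebowitz, Rose and Speer \cite{LRS}. The $\Phi^4_3$ theory goes back to Glimm and Jaffe \cite{GJ}; see also \cite{BFS}. We use the variational approach of Barashkov and Gubinelli \cite{BG1}, who also showed that the $\Phi^4_3$ measure is singular with respect to the free field \cite{BG2}.

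\subsubsection{Strong solutions}
After \cite{B94,B96}, Deng, Nahmod and Yue treated all odd powers in dimension two \cite{DNY1}, and they developed a local theory for the whole subcritical range \cite{DNY2}. In dimension three, invariance is known when $|u|^2$ is smoothed by a Hartree potential, which makes the problem subcritical \cite{B97,DNY3}. Bringmann, Deng, Nahmod and Yue proved invariance of the $\Phi^4_3$ measure for the cubic wave equation, which is also subcritical \cite{BDNY}. A second critical problem is the one-dimensional cubic NLS with white noise data, for which a strong solution has just been announced \cite{WN}. For fractional equations on the circle we refer to \cite{ST,LW}, and to \cite{WYZZ} for recent work with Gibbs data of negative regularity.

\subsubsection{Compactness methods}
Albeverio and Cruzeiro \cite{AC} built stationary solutions of the two-dimensional Euler equation by compactness. Burq, Thomann and Tzvetkov \cite{BTT} brought this method to dispersive equations. Oh and Thomann \cite{OT} applied it to the NLS in dimension two, and theirs is the closest earlier counterpart of Theorem \ref{thm-nls}. In these works the nonlinearity converges at each fixed time. To our knowledge, no solutions of the three-dimensional cubic NLS with Gibbs data were known, whether weak or strong, local or global.

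\subsubsection{Wave kinetic theory}
Deng and Hani \cite{DH1,DH2} derived the wave kinetic equation for $d\ge3$, introducing molecules and the cancellation of irregular chains. Vassilev \cite{V} adapted these tools to the MMT model in $d=1$, where the counting estimates are much weaker, and reached times close to $T_{\mathrm{kin}}^{5/8}$. Her approach has since been applied to the $\beta$-FPUT chain \cite{Wu,VW}.

Part of our argument resembles the strategy of \cite{V}. Diagrams related by a \textit{twist} have the same oscillating factor. They differ only in sign and in which bond carries the spectrum, so they should be added before they are estimated. The remaining diagrams can be bounded by lossy counting, as long as one stays well below the kinetic time. In \cite{V} the sum over twists is small because the spectrum is smooth. At thermal equilibrium it is instead a multiple of the resonance factor, and this produces the counterterm in \eqref{REN}.

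\subsection{High-level proof overview}
We split the nonlinearity into frequency scales,
\[
\cN_N=\cN_R+\sum_{R\le M<N}(\cN_{2M}-\cN_M).
\]
For the NLS, a fixed Fourier mode of each summand has size about one. We show that its time integral is bounded by a negative power of $M$, uniformly in $N$. The argument has five parts.

\begin{itemize}
\item A \textbf{transfer principle} reduces estimates under $\rho_N$ to estimates for a Gaussian field, plus an explicit cubic term, plus an arbitrary smoother function. This part follows \cite{BG1}.

\item A \textbf{corrector} averages scale $M$ along the linear flow, over a time slightly longer than the linear period. Since $u^N$ is stationary, this short expansion can be used at all times. The device is the resolvent method familiar from \cite{KV}.

\item A \textbf{counting argument} disposes of the nearly resonant terms, and of the molecules whose two atoms share a single or a double bond.

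\item \textbf{Twisting} handles the triple bonds, for which counting gives no decay. The sum of the three twisted diagrams cancels the counterterm of scale $M$, up to a small error.

\item A \textbf{downward induction on scales} controls the action of much higher frequencies on the corrector. It replaces the infinite iteration of normal forms in \cite{GKO}.
\end{itemize}

Defining a singular nonlinearity through its time integral along a stationary process is also the idea behind energy solutions of the KPZ equation \cite{GoJ}. There the estimates come from the noise, which is absent here.

\section{Preparations}\label{sec-prep}

\subsection{Parameters, notations, and norms}\label{subsec-param}
To treat both settings together, we measure frequencies by
\[
|k|_*:=|k|_\infty^{d/3},\qquad\jb k:=1+|k|_*.
\]
The function $|\cdot|_*$ satisfies the triangle inequality, and balls always refer to it. A ball of radius $L\ge1$ contains $O(L^3)$ modes, and $P_L$ projects onto $|k|_*\le L$. We set $\Delta_0=P_1$ and $\Delta_j=P_{2^j}-P_{2^{j-1}}$, and we write $f^{(j)}=\Delta_jf$. The support of $\Delta_j$ is the $j$-th \textit{shell}. We use Bernstein's inequality
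\[
\|P_Lf\|_q\lesssim L^{\frac3p-\frac3q}\|P_Lf\|_p\qquad(2\le p\le q\le\infty)
\]
and the theorem of M.~Riesz that the $P_L$ are uniformly bounded on $L^4$. We write $(f,g)=\mathrm{Re}\int f\overline g$, $\|f\|_{\ell^1}=\sum_k|f_k|$, $z^+=z$ and $z^-=\overline z$. The $\gamma$-H\"older seminorm on $[0,1]$ is denoted by $[\,\cdot\,]_\gamma$.

Fix $\gamma\in[\frac34,1)$, with $\gamma=\frac34$ for the MMT model, and set
\[
\kappa:=\frac{1-\gamma}{100},\qquad A:=\Big\lceil\frac{40}\kappa\Big\rceil.
\]
A constant $C$ that appears in an exponent depends only on $\gamma$, and only finitely many such constants occur. We fix $\epsilon>0$ so small that $C\epsilon<\kappa/10$ for all of them, and we assume
\begin{equation}\label{eq-n}
\frac{3\sigma}d\ge2-\epsilon,\qquad\text{so that}\qquad n(k)\lesssim\jb k^{-2+\epsilon}.
\end{equation}
For the NLS this holds for every $\epsilon$. For the MMT model it defines $\sigma_0:=(2-\epsilon)/3$. Implicit constants may depend on $\sigma,\lambda,\gamma,\epsilon$, on moment exponents, and on the constant $C_1$ of Definition \ref{def-cutoff}. They never depend on $N$.

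\subsection{Ansatz}
Let $N=2^J$. For $|k|_*\le N$, let $B_k$ be independent complex Brownian motions with $\E|B_k(1)|^2=1$. We reveal a Gaussian field one shell at a time. For $k$ in the $j$-th shell and $0\le t\le J+1$, set
\[
X_k(t):=\sqrt{n(k)}\int_0^t\mathbf 1_{[j,j+1]}\diff B_k,\qquad n_t(k):=\E|X_k(t)|^2\le n(k).
\]
The parameter $t$ here is auxiliary and has no relation to the time in \eqref{GAL}. The field $X:=X(J+1)$ has density proportional to $\exp(-\sum\omega(k)|u_k|^2)$.

For a multiplier $\psi$, let $W=\psi X(t)$ and $a=\E|W(x)|^2$, and define
\[
\XX[W]:=(|W|^2-2a)W,\qquad\Aop[W]z:=2(|W|^2-a)z+W^2\overline z.
\]
The real-linear operator $\Aop[W]$ is symmetric for $(\cdot,\cdot)$. The processes $\XX(t):=\XX[X(t)]$ and $\Aop(t):=\Aop[X(t)]$ are martingales. Our ansatz for a sample of $\rho_N$ is
\begin{equation}\label{eq-ansatz}
u=X+\Upsilon+K,\qquad\Upsilon^{(j)}:=-\lambda\int_j^{j+1}n\Delta_j\XX(t)\diff t,
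\end{equation}
where the remainder is measured by
\[
\|K\|_\cK:=\sup_j2^{(1-4\epsilon)j}\|K^{(j)}\|_2.
\]

We call a nonnegative function $Q$ of the Brownian motions \textit{tame} if each of its moments is bounded uniformly in $N$ and in all scales, modes, times and multipliers involved. We write $f\lessapprox g$ if $f\le QL^{C\epsilon}g$ for a tame $Q$, where $L$ is the largest scale named in the estimate. Products and averages of tame variables are tame. The maximum of $L^{O(1)}$ tame variables is $\lessapprox1$. By hypercontractivity \cite[Theorem 5.10]{Ja}, the modulus of an element of a Wiener chaos of bounded degree is tame as soon as its second moment is bounded.

\subsection{Cutoffs and the corrector}\label{subsec-corrector}

\begin{definition}[Cutoffs]\label{def-cutoff}
Fix a large constant $C_1$, and let $M\le N$ be dyadic. A \textit{cutoff at scale $M$} is an even function $\chi:\Z^d\to[0,1]$ which equals $1$ for $|k|_*\le M$, vanishes for $|k|_*>\min(C_1M,N)$, and satisfies
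\begin{equation}\label{eq-var}
\sum_l|\chi(l+h)-\chi(l)|\le C_1M^2|h|_*\qquad\text{for }|h|_*\le M.
\end{equation}
\end{definition}

The function $P_M$ is a cutoff at scale $M$, and so is $P_{2M}$ if $2M\le N$. For a regularization, the left side of \eqref{eq-var} is $O(|h|R^{d-1})$. Hence, if $C_1$ is chosen in terms of $\varphi$, then $\chi_R$ is a cutoff at a scale $M\sim R^{d/3}$ whenever $R$ is large and $N\ge C_1M$.

Let $\chi,\chi'$ be two cutoffs at a large scale $M$, and let $|k|_*\le M^{1/4}$. For $\mathbf k=(k_1,k_2,k_3)$ with $k_1-k_2+k_3=k$, define
\begin{gather*}
m(\mathbf k):=\prod_{i=1}^3\chi(k_i)-\prod_{i=1}^3\chi'(k_i),\qquad\Omega(\mathbf k):=\omega(k_1)-\omega(k_2)+\omega(k_3),\\
\Gamma:=M^{\frac{3\sigma}d-\frac1{16}},\qquad g(\mathbf k):=\frac{m(\mathbf k)}{\Gamma+i\Omega(\mathbf k)}.
\end{gather*}
Note that $\Gamma\ge M^{\frac{31}{16}-\epsilon}$. The function $m$ is supported in
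\[
\mathfrak S:=\big\{\mathbf k:\ k_1-k_2+k_3=k,\ \ M<\max_i|k_i|_*\le C_1M\big\}.
\]
By the triangle inequality,
\begin{equation}\label{eq-twohigh}
\text{each }\mathbf k\in\mathfrak S\text{ has at least two entries with }|k_i|_*>M/4.
\end{equation}
Colons denote Wick ordering. For the variables $u_k$, it is taken with respect to independent complex Gaussians of variance $n(k)$. We define the cubic term of scale $M$ and its \textit{corrector} by
\[
\sF(u):=\sum_{\mathbf k}m(\mathbf k)\wick{u_{k_1}\overline{u_{k_2}}u_{k_3}},\qquad\sG(u):=\sum_{\mathbf k}g(\mathbf k)\wick{u_{k_1}\overline{u_{k_2}}u_{k_3}}.
\]
The derivative of $\sG$ in the direction $z$ is
\begin{equation}\label{eq-DG}
D\sG(u)[z]=\sum_{\mathbf k}g(\mathbf k)\big(z_{k_1}\wick{\overline{u_{k_2}}u_{k_3}}+\overline{z_{k_2}}\,u_{k_1}u_{k_3}+z_{k_3}\wick{u_{k_1}\overline{u_{k_2}}}\big).
\end{equation}
Since $\chi(k)=\chi'(k)=1$ and $-i\Omega g=\Gamma g-m$, we have
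\begin{align}
(\cN_\chi-\cN_{\chi'})(u)_k&=\lambda\sF(u)+2\lambda^2(S_\chi-S_{\chi'})u_k,\label{eq-diff}\\
D\sG(u)[-i\omega u]&=\Gamma\sG(u)-\sF(u).\label{eq-hom}
\end{align}
Finally, set $\Pi:=P_{\min(C_1M,N)}$, $M':=\min(M^A,N)$, and
\begin{equation}\label{eq-R}
\sR(u):=D\sG(u)[-i\cN_{M'}(u)]+2\lambda(S_\chi-S_{\chi'})u_k.
\end{equation}

\subsection{The main estimates}
The theorems follow from three propositions. Only the last one concerns the dynamics.

\begin{proposition}[Transfer principle]\label{prop-transfer}
Let $f\ge0$ be a Borel function on the range of $P_N$. Suppose there is a tame $Q$ such that, almost surely,
\[
f(X+\Upsilon+K)\le Q\,(1+\|K\|_\cK)^5\qquad\text{for all }K.
\]
Then $\|f\|_{L^p(\rho_N)}\lesssim1$ for every $p<\infty$. In particular,
\begin{equation}\label{eq-mode}
\|u_k\|_{L^p(\rho_N)}\lesssim\jb k^{-1+C\epsilon}.
\end{equation}
\end{proposition}

\begin{proposition}[Bounds on the corrector]\label{prop-static}
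In the setting of Section \ref{subsec-corrector}, for every $p<\infty$,
\begin{gather*}
\|\sF\|_{L^p(\rho_N)}\lesssim M^{C\epsilon},\qquad\big\|\,\|\Pi\cN_{M'}(u)\|_2\big\|_{L^p(\rho_N)}\lesssim M^{\frac32+C\epsilon},\\
\|\Gamma\sG\|_{L^p(\rho_N)}+\|\sR\|_{L^p(\rho_N)}\lesssim M^{-\frac1{128}+C\epsilon}.
\end{gather*}
\end{proposition}

\begin{proposition}[Averaging of high frequencies]\label{prop-average}
Let $\chi$ be a cutoff at scale $M$, and let $B>0$. With probability $1-O_B(M^{-B})$,
\[
\max_{|k|_*\le M^{1/4}}\Big[\int_0^{\,\cdot}(\cN_N-\cN_\chi)(u^N(s))_k\diff s\Big]_\gamma\le2M^{-\kappa}.
\]
\end{proposition}

\subsection{Molecules}
All the Feynman diagrams that we need have two vertices. We borrow the terminology of \cite{DH1,V}.

\begin{definition}[Two-atom molecules]\label{def-molecule}
Fix $a\in\{1,2\}$, $b\in\{2,3\}$, signs $\zeta_i,\zeta_i'$, times $t,t'$, a mode $h$, a ball $\mathcal B$ of radius $L\ge1$, and a scale $L'\ge1$. A \textit{molecule of type $(a,b)$} is a random variable
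\[
\cT=\sum_{\mathbf p,\mathbf p'}c(\mathbf p,\mathbf p')\ \wick{\prod_{i=1}^aX_{p_i}^{\zeta_i}(t)}\ \ \wick{\prod_{i=1}^bX_{p_i'}^{\zeta_i'}(t')},\qquad|c|\le1,
\]
where the sum is restricted by
\[
\sum_i\zeta_ip_i+\sum_i\zeta_i'p_i'=h,\qquad\sum_i\zeta_ip_i\in\mathcal B,\qquad|p_i'|_*\le L'.
\]
The two Wick products are the \textit{atoms}. We regard them as joined by a parent-child bond, whose wave number ranges over a translate of $\pm\mathcal B$. The product formula \cite[Theorem 3.15]{Ja} gives $\cT=\cT_1+\cT_2+\cT_3$, where $\cT_r$ collects the terms with $r-1$ pairings between the atoms. Each pairing is a further bond, so we call these the \textit{single}, \textit{double} and \textit{triple bond} parts. If $a=1$, then $\cT_3=0$.
\end{definition}

\subsection{Statement of the counting estimates}

\begin{proposition}[Bound on molecules]\label{prop-molecule}
For every molecule,
\[
\|\cT_1\|_{L^2(\PP)}+\|\cT_2\|_{L^2(\PP)}\lesssim L^{1+\epsilon}(L')^{2\epsilon}.
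\]
For a molecule of type $(2,3)$,
\begin{equation}\label{eq-T3}
|\cT_3|\lesssim\big(|X_h(t')|+|X_{-h}(t')|\big)\sum_{\zeta_1p_1+\zeta_2p_2\in\mathcal B}n(p_1)n(p_2)\sup_{\mathbf p'}|c(\mathbf p,\mathbf p')|.
\end{equation}
\end{proposition}

\begin{proposition}[Three-vector counting]\label{prop-3vc}
In the setting of Section \ref{subsec-corrector},
\[
\sum_{\mathbf k\in\mathfrak S}\ \prod_{i=1}^3\jb{k_i}^{-2}\lesssim1,\qquad\sum_{\mathbf k\in\mathfrak S}\frac\Gamma{|\Gamma+i\Omega(\mathbf k)|}\prod_{i=1}^3\jb{k_i}^{-2}\lesssim M^{-\frac1{64}}.
\]
\end{proposition}

\section{Discussion of proof and results}\label{sec-discussion}
This section concerns the NLS and is not used in the proofs.

\subsection{The obstruction at fixed time}
The compactness method of \cite{AC,BTT,OT} starts from a uniform moment bound on $\partial_tu^N_k$. In dimension three, Remark \ref{rmk-diverge} gives instead
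\begin{equation}\label{eq-diverge}
\E|\partial_tu_k^N|^2=\omega(k)+2\lambda^2S_N+O(1),
\end{equation}
which grows like $\log N$. Tightness must therefore come from oscillation in time.

\subsection{Time scales}
The modes of size $M$ have amplitude $M^{1/2}$ in physical space. Their linear time is $M^{-2}$, their nonlinear time is $M^{-1}$, and their kinetic time is $1$. After rescaling, this is the kinetic regime in a box of size $M$ with nonlinearity of strength $M^{-1}$. To follow these modes for a unit of time, one would need expansions of unbounded order, as in \cite{DH1}.

Their effect on the low modes, however, averages out much sooner. We average over a time $\Gamma^{-1}=M^{-2+\frac1{16}}$, for which one step of the expansion is enough. This is also why the method does not give uniqueness: it never compares two solutions over a kinetic time.

\subsection{Twisting at equilibrium}
Inserting the nonlinearity into \eqref{eq-DG} produces two-atom molecules. Counting bounds the single and double bonds by $\Gamma^{-1}M\ll1$. For a triple bond it gives only $\Gamma^{-1}M^2\gg1$.

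There are three triple bonds, shown in Figure \ref{fig-twist}. One passes from the middle diagram to either neighbor by exchanging the branching child with a paired leaf of the opposite sign. This resembles the unit twist of \cite{V}, but occurs here inside a triple bond. The weights add up to
\[
n(k_1)n(k_2)n(k_3)\Big(\frac1{n(k_1)}-\frac1{n(k_2)}+\frac1{n(k_3)}\Big)=n(k_1)n(k_2)n(k_3)\,\Omega(\mathbf k).
\]
This is the classical identity that makes the Rayleigh--Jeans spectrum stationary for the wave kinetic equation. The factor $\Omega$ cancels the denominator of $g$, and the sum that remains is the one defining $S_\chi-S_{\chi'}$.

\begin{figure}[ht]
\begin{tikzpicture}
\foreach \pos/\one/\two/\three/\wt in {0/solid/dashed/dashed/{+n(k_2)n(k_3)},4.8/dashed/solid/dashed/{-n(k_1)n(k_3)},9.6/dashed/dashed/solid/{+n(k_1)n(k_2)}}{
\begin{scope}[xshift=\pos cm]
\node[circle,draw,inner sep=2.5pt] (p) at (0,0) {};
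\node[circle,draw,inner sep=2.5pt] (q) at (2.4,0) {};
\draw[thick,\one] (p) to[bend left=60] node[above] {\tiny $k_1$} (q);
\draw[thick,\two] (p) to node[above] {\tiny $k_2$} (q);
\draw[thick,\three] (p) to[bend right=60] node[above] {\tiny $k_3$} (q);
\draw (-.7,0) -- node[above] {\tiny $k$} (p);
\draw (q) -- node[above] {\tiny $k$} (3.1,0);
\node at (1.2,-1.3) {\small $\wt$};
\end{scope}}
\end{tikzpicture}
\caption{The three triple bonds and their weights. The parent-child bond is solid and the pairings are dashed.}
\label{fig-twist}
\end{figure}

\subsection{Plan of the paper}
Section \ref{sec-counting} proves Propositions \ref{prop-molecule} and \ref{prop-3vc}. Sections \ref{sec-stage1}, \ref{sec-stage2} and \ref{sec-stage3} prove Propositions \ref{prop-transfer}, \ref{prop-static} and \ref{prop-average}, in that order. The theorems are deduced in Section \ref{sec-final}.

\section{Counting estimates}\label{sec-counting}

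\begin{lemma}[Sums over balls]\label{lem-sums}
If $0\le\alpha<3$ and $E\subset\Z^d$ is finite, then
\begin{equation}\label{eq-rearr}
\sum_{p\in E}\jb p^{-\alpha}\lesssim|E|^{1-\frac\alpha3}.
\end{equation}
Moreover $(n*n)(q)\lesssim\jb q^{-1+2\epsilon}$. For every ball $\mathcal B$ of radius $L\ge1$ and every $q$,
\[
\sum_{\mathcal B}n\lesssim L^{1+\epsilon},\qquad\sum_{\mathcal B}n*n\lesssim L^{2+2\epsilon},\qquad\sum_{p\in\mathcal B}n(p)(n*n)(q-p)\lesssim L^{3\epsilon}.
\]
In particular $S_L\lesssim L^{3\epsilon}$.
\end{lemma}

\begin{proof}
The sum in \eqref{eq-rearr} is largest when $E$ consists of the modes nearest to the origin, and it is then estimated shell by shell. For $n*n$, split the sum into the regions $|p|_*\le\frac12|q|_*$ and $|q-p|_*\le\frac12|q|_*$, and the rest, where $\jb p\sim\jb{q-p}\gtrsim\jb q$. By \eqref{eq-n}, each region contributes $O(\jb q^{-1+2\epsilon})$. The three displayed bounds follow from \eqref{eq-rearr}, since the last summand is $O(\jb p^{-3+3\epsilon}+\jb{q-p}^{-3+3\epsilon})$.
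\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-molecule}]
A sum of Wick monomials of bounded degree, with coefficients $b(q_1,\dots,q_r)$, has second moment $\lesssim\sum|b|^2n(q_1)\cdots n(q_r)$.

For $\cT_1$, fix $q=\sum_i\zeta_ip_i\in\mathcal B$. By Lemma \ref{lem-sums}, the sum over $\mathbf p'$ is $\lesssim(L')^{3\epsilon}$. The sum over $\mathbf p$ is at most $n(q)$ or $(n*n)(q)$. Summing over $q$ gives $\E|\cT_1|^2\lesssim L^{2+2\epsilon}(L')^{3\epsilon}$.

A pairing joins two factors with opposite signs and the same mode $p$, and it has weight at most $n(p)$. In $\cT_2$, once the unpaired modes are fixed, $p$ ranges over a ball of radius $L$. The coefficient is therefore $O(L^{1+\epsilon})$. There are at most three unpaired modes, their signed sum is $h$, and all but at most one of them lie in the ball of radius $L'$ around the origin. The sum of their weights is thus $\lesssim(L')^{3\epsilon}$, which gives the bound on $\cT_2$.

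In $\cT_3$ the only unpaired mode is $\pm h$, and \eqref{eq-T3} follows.
\end{proof}

\begin{corollary}[Gaussian objects]\label{cor-gauss}
Let $|\psi|,|\psi'|\le1$, $W=\psi X(t)$ and $a=\E|W(x)|^2$. Then:
\begin{enumerate}[(a)]
\item $\|P_LW\|_\infty\lessapprox L^{1/2}$, and $\|P_L(|W|^2-a)\|_\infty+\|P_L(W^2)\|_\infty\le QL^{1+2\epsilon}$ with $Q$ tame.
\item $\|\psi\Upsilon^{(j)}\|_\infty\lessapprox2^{-j/2}$, and $|\Upsilon^{(j)}_k|\lessapprox2^{-2j}$ for each $k$.
\item Each Fourier coefficient of $W^\pm(\psi'\Upsilon^{(j)})^\pm$ is $\lessapprox2^{-j}$ in modulus, for all choices of signs.
\item $\|P_L\Aop[W]\Upsilon^{(j)}\|_2\lessapprox L^{1/2}$ for $1\le L\lesssim2^j$.
\end{enumerate}
\end{corollary}

\begin{proof}
The fields in (a) and (b) are stationary in space, so their Fourier coefficients are orthogonal. For $t\le j+1$, Lemma \ref{lem-sums} gives $\E|\XX(t)_k|^2\lesssim2^{3\epsilon j}$, which bounds $\Upsilon_k^{(j)}$. By the same lemma, the pointwise variances of the four fields are $O(L^{1+\epsilon})$, $O(L^{2+2\epsilon})$, $O(L^{2+2\epsilon})$ and $O(2^{-j+5\epsilon j})$. Hypercontractivity bounds their $L^{3/\epsilon}(\T^d)$ norms, and Bernstein's inequality then gives (a) and (b).

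In (c) and (d), insert the definition \eqref{eq-ansatz}. Each Fourier coefficient is $O(2^{-2j+\epsilon j})$ times an average of molecules whose two scales equal $2^j$. In (c) they have type $(1,3)$, and the claim follows from Proposition \ref{prop-molecule}. In (d) they have type $(2,3)$, and the sum in \eqref{eq-T3} is $O(2^{2j+2\epsilon j})$. The coefficient at mode $k$ is then $\lessapprox2^{-j}+\jb k^{-1}$. We sum its square over $|k|_*\le L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-3vc}]
By symmetry we may assume $|k_1|_*\ge|k_3|_*$. By \eqref{eq-twohigh}, we then have $|k_1|_*>M/4$ and
\[
\prod_i\jb{k_i}^{-2}\lesssim M^{-4}\big(\jb{k_2}^{-2}+\jb{k_3}^{-2}\big).
\]
There are $O(M^3)$ values of $k_1$. By \eqref{eq-rearr}, a subset of $\mathfrak S$ with $O(\beta M^3)$ values of $k_3$ for each $k_1$ therefore has total weight $O(\beta^{1/3})$. Taking $\beta=1$ proves the first bound.

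We claim that, for $M^{-1}\le\beta\le1$, the condition $|\Omega|\le\beta M^{3\sigma/d}$ defines such a subset.
\begin{enumerate}
\item For the NLS, $\Omega=1+|k|^2-2(k_1-k)\cdot(k_3-k)$, and some coordinate of $k_1-k$ has size $\gtrsim M$. Once the other two coordinates of $k_3$ are fixed, the corresponding one lies in an interval of length $O(\beta M)$.
\item For the MMT model, concavity gives
\[
\Omega\ge|k_1|^\sigma+|k_3|^\sigma-(|k_1|+|k_3|)^\sigma-|k|^\sigma\ge(2-2^\sigma)|k_3|^\sigma-|k|^\sigma.
\]
Here $|k|^\sigma\le M^{3\sigma/4}\le\beta M^{3\sigma}$. Hence $|k_3|\lesssim\beta^{1/\sigma}M^3\le\beta M^3$.
\end{enumerate}
This proves the claim. Outside this subset, $\Gamma/|\Gamma+i\Omega|\le\beta^{-1}M^{-1/16}$. The second sum is therefore $\lesssim\beta^{1/3}+\beta^{-1}M^{-1/16}$, and we take $\beta=M^{-3/64}$.
\end{proof}

We also need to know that a triple bond at scale $M$ hardly depends on its external mode.

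\begin{lemma}[Dependence on the external mode]\label{lem-cont}
Let $\chi,\chi'$ be cutoffs at scale $M$, let $e=(\chi-\chi')n$, and let $|w|\lesssim n*n$. For $|k|_*\le M/2$,
\[
|(e*w)(k)-(e*w)(0)|\lesssim M^{-1+3\epsilon}|k|_*.
\]
\end{lemma}

\begin{proof}
The difference equals $\sum_l(e(l+k)-e(l))w(-l)$. In each nonzero term $|l|_*\sim|l+k|_*\sim M$. Hence $|w(-l)|\lesssim M^{-1+2\epsilon}$ and
\[
|n(l+k)-n(l)|\lesssim n(l)\frac{|k|}{|l|}\lesssim M^{-3+\epsilon}|k|_*.
\]
Together with \eqref{eq-var}, this gives $\sum_l|e(l+k)-e(l)|\lesssim M^\epsilon|k|_*$.
\end{proof}

\section{Stage 1: Reduction to Gaussian fields}\label{sec-stage1}
In this section we prove Proposition \ref{prop-transfer}. The method, including the change of drift, is that of Barashkov and Gubinelli \cite{BG1}. We give the details because they treat a real field with a smooth cutoff.

\subsection{The variational formula}
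A \textit{drift} is a progressively measurable process $\dot Z(t)$, square integrable on $[0,J+1]$, whose Fourier support lies in the $j$-th shell when $j\le t<j+1$. Set $Z=\int_0^{J+1}\dot Z\diff t$ and
\[
\mathcal J(Z):=\E\Big[V_N(X+Z)+\int_0^{J+1}\|\omega^{1/2}\dot Z(t)\|_2^2\diff t\Big].
\]
We use the Bou\'e--Dupuis formula \cite{BD} in the form given in \cite{U}. It states that if $F$ is a functional of a standard finite-dimensional Brownian motion $\beta$, and $F$ and $e^{-F}$ are square integrable, then
\[
-\log\E e^{-F(\beta)}=\inf_v\E\Big[F\Big(\beta+\int_0^{\,\cdot}v\Big)+\frac12\int|v|^2\Big],
\]
where $v$ ranges over progressively measurable processes with square integrable paths. Since $V_N$ is a polynomial that is bounded below, we obtain for bounded Borel $\phi$
\begin{equation}\label{eq-BD}
\log\int e^\phi\diff\rho_N=\inf_Z\mathcal J(Z)-\inf_Z\big(\mathcal J(Z)-\E\phi(X+Z)\big).
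\end{equation}
We may restrict to drifts with $\mathcal J(Z)<\infty$. For these, $\E\|Z\|_4^4$ and $\E\int\|\dot Z\|_2^2$ are finite, so all the expectations below exist.

Write $\nu_j:=n\Delta_j$ and $Z^{\flat j}:=\sum_{i<j/4}Z^{(i)}$. The function $Z^{\flat j}$ is determined by time $j$. For $j\le t<j+1$, define
\[
\ell(t):=\dot Z(t)+\lambda\nu_j\big(\XX(t)+\Aop(t)Z^{\flat j}\big),
\]
and set
\[
\Lambda:=\int_0^{J+1}\|\omega^{1/2}\ell(t)\|_2^2\diff t,\qquad\Xi:=1+\Lambda+\frac\lambda2\|Z\|_4^4,\qquad K:=Z-\Upsilon.
\]
Then
\begin{equation}\label{eq-Kj}
K^{(j)}=\int_j^{j+1}\big(\ell(t)-\lambda\nu_j\Aop(t)Z^{\flat j}\big)\diff t.
\end{equation}
By Corollary \ref{cor-gauss}(a), $\|\Aop(t)\|_{L^2\to L^2}\le Q2^{(1+2\epsilon)j}$ for $t\le j+1$. It follows that
\begin{equation}\label{eq-K}
\|K\|_\cK\le Q\,\Xi^{1/2}.
\end{equation}
Here and below, the tame variables do not depend on the drift. We also have $\|K\|_2\le\|Z\|_2+\|\Upsilon\|_2\le Q\,\Xi^{1/4}$. Interpolating with \eqref{eq-K}, and using Corollary \ref{cor-gauss}(b) and the Cauchy--Schwarz inequality, we get
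\begin{equation}\label{eq-interp}
\|K^{(j)}\|_2\lessapprox2^{-\frac{3j}4}\,\Xi^{\frac7{16}},\qquad\|Z^{(j)}\|_2\lessapprox2^{-\frac j2}\,\Xi^{\frac7{16}},\qquad\|Z^{\flat j}\|_{\ell^1}\lesssim2^{\frac{3j}8}\,\Xi^{\frac14}.
\end{equation}

\subsection{Bounds on the cost}

\begin{lemma}\label{lem-cost}
There is a number $c_N$, independent of the drift, such that
\[
|\mathcal J(Z)-c_N-\E\,\Xi|\le\tfrac12\E\,\Xi+O(1).
\]
\end{lemma}

\begin{proof}
Write $\XX=\XX[X]$, $\Aop=\Aop[X]$ and $q(z)=2(X,z)+\|z\|_2^2$. Expanding the quartic gives
\[
V_N(X+Z)=V_N(X)+2\lambda(\XX,Z)+\lambda(\Aop Z,Z)+2\lambda(X,|Z|^2Z)+\frac\lambda2\|Z\|_4^4+2\lambda^2S_Nq(Z).
\]
We decompose
\[
(\Aop Z,Z)=2\sum_j(\Aop Z^{\flat j},Z^{(j)})+I_1,\qquad I_1:=\sum_{\min(i,j)\ge\frac14\max(i,j)}(\Aop Z^{(i)},Z^{(j)}).
\]
By the martingale property,
\[
\E(\XX+\Aop Z^{\flat j},Z^{(j)})=\E\int_j^{j+1}\big(\XX(t)+\Aop(t)Z^{\flat j},\dot Z(t)\big)\diff t.
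\]
Completing the square in $\dot Z$, we find that $\mathcal J(Z)$ equals
\[
\E\big[\Xi+\lambda I_1+2\lambda I_2+\lambda^2I_3\big]
\]
plus a number independent of the drift. Here $I_2:=(X,|Z|^2Z)$ and
\[
I_3:=2S_Nq(Z)-\sum_j\int_j^{j+1}\big(2\Aop(t)\nu_j\XX(t)+\Aop(t)\nu_j\Aop(t)Z^{\flat j},Z^{\flat j}\big)\diff t.
\]
We show that each $I_r$ is the sum of a term independent of the drift and a term bounded by $Q\,\Xi^{15/16}$. The lemma then follows from Young's inequality.

\smallskip
\noindent\textit{The term $I_1$.} By symmetry, it suffices to consider $j/4\le i\le j$. We write
\[
(\Aop Z^{(i)},Z^{(j)})=(\Aop Z^{(i)},K^{(j)})+(K^{(i)},\Aop\Upsilon^{(j)})+(\Aop\Upsilon^{(i)},\Upsilon^{(j)}).
\]
In the first term, the coefficients of $\Aop$ may be projected by $P_{2^{j+1}}$. By Corollary \ref{cor-gauss}(a), \eqref{eq-K} and \eqref{eq-interp}, this term is $\lessapprox2^{-i/2}\,\Xi^{15/16}$. By Corollary \ref{cor-gauss}(d), the second is $\lessapprox2^{-i/4}\,\Xi^{7/16}$. Both bounds are summable, because $i\ge j/4$. The third term does not depend on the drift.

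\smallskip
\noindent\textit{The term $I_2$.} We telescope $|Z|^2Z$ over the shells. Up to conjugations, this gives three terms for each $j$, of the form
\[
\int W\,Z^{(j)}Z'Z'',\qquad W=P_{3\cdot2^j}X,\quad Z',Z''\in\Big\{\sum_{i\le j}Z^{(i)},\ \sum_{i<j}Z^{(i)}\Big\}.
\]
Split $Z^{(j)}=K^{(j)}+\Upsilon^{(j)}$. The contribution of $K^{(j)}$ is at most
\[
\|W\|_\infty\|K^{(j)}\|_2\|Z'\|_4\|Z''\|_4\lessapprox2^{-j/4}\,\Xi^{15/16}.
\]
In the contribution of $\Upsilon^{(j)}$, we replace $Z'$ and $Z''$ by $Z^{\flat j}$. Since $\|W\Upsilon^{(j)}\|_\infty\lessapprox1$, the error is $\lessapprox2^{-j/8}\,\Xi^{11/16}$ by \eqref{eq-interp}. By Corollary \ref{cor-gauss}(c), what remains is $\lessapprox2^{-j}\|Z^{\flat j}\|_{\ell^1}^2\lesssim2^{-j/4}\,\Xi^{1/2}$.

\smallskip
\noindent\textit{The term $I_3$.} For $j<t<j+1$, set
\[
s_t(k):=\partial_t(n_t*n_t*n_t)(k)=3(\nu_j*n_t*n_t)(k),\qquad\text{so that}\qquad\int_0^{j+1}s_t(0)\diff t=S_{2^j}.
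\]
Up to a factor $O(2^{-2j+\epsilon j})$, the Fourier coefficients of $\Aop(t)\nu_j\XX(t)$ are sums of molecules of type $(2,3)$ with both scales equal to $2^j$. The same holds, with type $(2,2)$, for the coefficients of $z_l$ and $\overline{z_l}$ in $(\Aop(t)\nu_j\Aop(t)z)_k$. In each case the triple bonds occur $4$ times through the term $2(|W|^2-a)$ of the outer operator, and twice through $W^2$. They add up to $2s_t(k)X_k(t)$ and $2s_t(k)z_k$, respectively.

On the Fourier support of $Z^{\flat j}$ we have $X_k(t)=X_k$. There Lemma \ref{lem-cont} also gives $|s_t(k)-s_t(0)|\lessapprox2^{-3j/4}$, this bound being trivial for $j\le2$. By Proposition \ref{prop-molecule}, the integrand in $I_3$ therefore equals $2s_t(0)q(Z^{\flat j})$, up to an error
\[
\lessapprox2^{-j}\big(\|Z^{\flat j}\|_{\ell^1}+\|Z^{\flat j}\|_{\ell^1}^2\big)+2^{-\frac{3j}4}\big(2^{\frac j8}\|Z\|_2+\|Z\|_2^2\big)\lesssim2^{-\frac j4}\,\Xi^{\frac12}.
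\]
The function $q$ is additive over shells. Up to $Q\,\Xi^{1/2}$, we thus have
\[
I_3=2\sum_j\int_j^{j+1}s_t(0)\diff t\sum_{i\ge j/4}q(Z^{(i)})=2\sum_iS_{\min(2^{4i},N)}\,q(Z^{(i)}).
\]
The weights on the right are $O(2^{12\epsilon i})$. By \eqref{eq-interp},
\[
\big|q(Z^{(i)})-2(X^{(i)},\Upsilon^{(i)})\big|\lessapprox2^{-i/4}\,\Xi^{7/8},
\]
and the subtracted term does not depend on the drift.
\end{proof}

\begin{lemma}\label{lem-trial}
There is a drift with $\E\,\Xi\lesssim1$.
\end{lemma}

\begin{proof}
Let $\mathfrak a(t)=\|\Aop(t)\|_{L^2\to L^2}$. We define, one shell after another,
\[
\dot Z(t)=-\lambda\nu_j\big(\XX(t)+\mathbf 1_{\{\mathfrak a(t)\le2^{9j/8}\}}\Aop(t)Z^{\flat j}\big),\qquad j\le t<j+1.
\]
Then $\|K^{(j)}\|_2\lesssim2^{-(\frac78-\epsilon)j}\sum_{i<j}\|Z^{(i)}\|_2$. The discrete Gronwall inequality gives $\sum_j\|Z^{(j)}\|_2\lesssim\sum_j\|\Upsilon^{(j)}\|_2$, which is tame. Since $\|K^{(j)}\|_4\lesssim2^{3j/4}\|K^{(j)}\|_2$, the norm $\|Z\|_4$ is tame as well. Finally, $\ell(t)$ vanishes unless $\mathfrak a(t)>2^{9j/8}$. Hence
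\[
\|\omega^{1/2}\ell(t)\|_2\lesssim2^{-j+\epsilon j}\,2^{-9j/8}\,\mathfrak a(t)^2\|Z\|_2\lessapprox2^{-j/8},
\]
and $\Lambda$ is tame.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-transfer}]
By \eqref{eq-BD} and Lemmas \ref{lem-cost} and \ref{lem-trial},
\[
\log\int e^\phi\diff\rho_N\le O(1)+\sup_Z\E\big[\phi(X+Z)-\tfrac12\Xi\big].
\]
Take $\phi=\min(f^{1/5},T)$. By the hypothesis and \eqref{eq-K}, there is a tame $Q$ with $\phi(X+Z)\le Q\,\Xi^{1/2}\le\frac12\Xi+\frac12Q^2$. Letting $T\to\infty$ gives $\int\exp(f^{1/5})\diff\rho_N\lesssim1$, which bounds all moments of $f$. For \eqref{eq-mode}, we apply this to $f=\jb k^{1-C\epsilon}|u_k|$, using Corollary \ref{cor-gauss}(b).
\end{proof}

\begin{remark}\label{rmk-diverge}
Integration by parts under $\rho_N$ gives
\[
\E|\partial_tu_k^N|^2=\int\frac{\partial^2H_N}{\partial u_k\partial\overline{u_k}}\diff\rho_N=\omega(k)+2\lambda^2S_N+2\lambda\int(\|u\|_2^2-a_N)\diff\rho_N.
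\]
Under \eqref{eq-ansatz}, the last integrand is $(\|X\|_2^2-a_N)+2(X,\Upsilon+K)+\|\Upsilon+K\|_2^2$. Its first term has bounded variance. Summing the others over shells with Corollary \ref{cor-gauss}(a)--(c), we bound the whole expression by $Q(1+\|K\|_\cK)^2$. Proposition \ref{prop-transfer} now gives \eqref{eq-diverge}.
\end{remark}

\section{Stage 2: Twisting}\label{sec-stage2}
We now prove Proposition \ref{prop-static}. We substitute $u=X+Y$, where $Y=\Upsilon+K$ and $K$ is arbitrary. Only modes with $|l|_*\le M'\le M^A$ occur, so we replace every field by its image under $P_{M'}$. We write $f=\cO(b)$ if
\[
|f|\le Q\,M^{C\epsilon}(1+\|K\|_\cK)^5\,b
\]
for a tame $Q$ that does not depend on $K$. All expressions below have degree at most five in $K$. Sums over the $O(\log M)$ shells are absorbed by this notation. By Proposition \ref{prop-transfer}, a function of $u$ that is $\cO(b)$ has $L^p(\rho_N)$ norm $\lesssim M^{C\epsilon}b$.

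Set $Y^\flat=P_{M^{1/4}}Y$ and $Y^\sharp=Y-Y^\flat$, and split $\Upsilon$ in the same way. For $|\psi|\le1$, Corollary \ref{cor-gauss}(b) and Bernstein's inequality give
\begin{equation}\label{eq-Y}
\begin{gathered}
\|K^{(j)}\|_2=\cO(2^{-j}),\qquad\|\psi Y^{(j)}\|_3=\cO(2^{-j/2}),\qquad\|\psi Y^{(j)}\|_6=\cO(1),\\
\|Y^\sharp\|_2=\cO(M^{-1/8}),\qquad\|Y^\flat\|_{\ell^1}+\|\Upsilon^\flat\|_{\ell^1}=\cO(M^{1/4}).
\end{gathered}
\end{equation}
To pass to physical space, we use the identity
\begin{equation}\label{eq-product}
\Gamma g(\mathbf k)=\int_0^\infty\Gamma e^{-\Gamma s}\Big(\psi_s(k_1)\overline{\psi_s(k_2)}\psi_s(k_3)-\psi_s'(k_1)\overline{\psi_s'(k_2)}\psi_s'(k_3)\Big)\diff s,
\end{equation}
where $\psi_s=\chi e^{-is\omega}$ and $\psi_s'=\chi'e^{-is\omega}$. Thus $\Gamma g$, like $m$, is an average of differences of product multipliers.

\subsection{The cubic terms}

\begin{lemma}\label{lem-cubic}
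We have $\sF(u)=\cO(1)$ and $\Gamma\sG(u)=\cO(M^{-1/128})$.
\end{lemma}

\begin{proof}
Let $c=m$ or $c=\Gamma g$, so that $|c|\le1$. By Proposition \ref{prop-3vc}, $\sum_{\mathbf k}|c(\mathbf k)|\prod_i\jb{k_i}^{-2}\lesssim\delta$, with $\delta=1$ in the first case and $\delta=M^{-1/64}$ in the second. It suffices to prove that
\[
\sum_{\mathbf k}c(\mathbf k)\wick{u_{k_1}\overline{u_{k_2}}u_{k_3}}=\cO(\delta^{1/2}+M^{-1/8}).
\]
We expand in $X$ and $Y$. In each term, the Wick ordering acts on the factors $X$.

\smallskip
\noindent\textit{Three factors $X$.} The second moment is $\lesssim M^{3\epsilon}\delta$.

\smallskip
\noindent\textit{Two factors $X$.} The term has the form $\sum_lT_lY_l^\pm$, where $T_l$ is a quadratic Wick polynomial in $X$. We write $Y=K+\Upsilon^\flat+\Upsilon^\sharp$.
\begin{itemize}
\item We have $\sum_l\jb l^2|K_l|^2=\cO(1)$ and $\E\sum_l\jb l^{-2}|T_l|^2\lesssim M^{2\epsilon}\delta$. By the Cauchy--Schwarz inequality, $K$ contributes $\cO(\delta^{1/2})$.
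\item If $|l|_*\le M^{1/4}$, both modes in $T_l$ have size $\sim M$ by \eqref{eq-twohigh}, so $T_l=\cO(M^{-1/2})$. By \eqref{eq-Y}, $\Upsilon^\flat$ contributes $\cO(M^{-1/4})$.
\item The shells of $\Upsilon^\sharp$ have $2^j>M^{1/4}$. Inserting \eqref{eq-ansatz} gives molecules of type $(2,3)$ with both scales equal to $2^j$, whose coefficients are bounded by $|c|\,n(l)\lesssim2^{-2j+\epsilon j}$. By Proposition \ref{prop-molecule}, the single and double bonds contribute $\cO(2^{-j})=\cO(M^{-1/4})$. By \eqref{eq-T3}, the triple bonds contribute $\cO(\delta)$.
\end{itemize}

\smallskip
\noindent\textit{At most one factor $X$.} Write $Y=Y^{\mathrm{hi}}+P_{M/4}Y$. By \eqref{eq-twohigh}, the terms without a factor $Y^{\mathrm{hi}}$ vanish. For the others we use \eqref{eq-product} and estimate each product in physical space. We omit the bounded multipliers from the notation; they localize every factor to modes of size $O(M)$.

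The terms with three factors $Y$ are at most $\|Y^{\mathrm{hi}}\|_3\|Y\|_3^2=\cO(M^{-1/2})$. In a term $XY^{\mathrm{hi}}Y$, we split the last factor into $Y^\sharp$ and $Y^\flat$. We then use
\[
\|XY^{\mathrm{hi}}Y^\sharp\|_1\le\|X\|_\infty\|Y^{\mathrm{hi}}\|_2\|Y^\sharp\|_2=\cO(M^{-1/8}),\qquad\|XK^{\mathrm{hi}}Y^\flat\|_1=\cO(M^{-1/2}).
\]
By Corollary \ref{cor-gauss}(c), the $k$-th coefficient of the remaining product $X\Upsilon^{\mathrm{hi}}Y^\flat$ is $\cO(M^{-1})\|Y^\flat\|_{\ell^1}=\cO(M^{-3/4})$.
\end{proof}

\subsection{Reduction to molecules}
From now on $\XX=\XX[X]$ and $\Aop=\Aop[X]$, where $X$ has been projected by $P_{M'}$.

\begin{lemma}\label{lem-nonlin}
We have $\|\Pi\XX\|_2=\cO(M^{3/2})$, $\|\Pi\Aop Y^\flat\|_2=\cO(M)$, and
\[
\big\|\Pi\big(\cN_{M'}(u)-\lambda\XX-\lambda\Aop Y^\flat\big)\big\|_2=\cO(M^{7/8}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem-sums}, each coefficient of $\XX$ is $\cO(1)$. This gives the first bound, and Corollary \ref{cor-gauss}(a) gives the second. Next,
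\[
\cN_{M'}(u)-\lambda\XX-\lambda\Aop Y^\flat=\lambda\big(\Aop Y^\sharp+2X|Y|^2+\overline XY^2+|Y|^2Y\big)+2\lambda^2S_{M'}u.
\]
Let $L_j=\max(M,2^j)$. Suppose we apply $\Pi$ to a product in which the factors $Y$ lie in shells of index at most $j$. Then only modes of size $O(L_j)$ of the remaining factor contribute. In particular $\|\Pi\Aop\Delta_j\|_{L^2\to L^2}=\cO(L_j)$.

Consider $\Aop Y^\sharp$. The shells with $M^{1/4}<2^j\le M$ contribute $\cO(M2^{-j/2})=\cO(M^{7/8})$. For $2^j>M$ we have $\|\Pi\Aop K^{(j)}\|_2=\cO(1)$ by \eqref{eq-Y}, and $\|\Pi\Aop\Upsilon^{(j)}\|_2=\cO(M^{1/2})$ by Corollary \ref{cor-gauss}(d).

In the terms quadratic in $Y$, a pair of shells $i\le j$ contributes
\[
\cO(L_j^{1/2})\,\|Y^{(i)}\|_6\|Y^{(j)}\|_3=\cO(M^{1/2}).
\]
Finally, $\||Y|^2Y\|_2=\|Y\|_6^3=\cO(1)$ and $S_{M'}\|\Pi u\|_2=\cO(M^{1/2})$.
\end{proof}

We expand \eqref{eq-DG} in the same way:
\[
D\sG(u)[z]=\sG_2[z]+\sG_1[z]+\sG_0[z].
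\]
Here $\sG_2=D\sG(X)$, the part $\sG_1$ is bilinear in $X$ and $Y^\flat$, and $\sG_0$ contains the products $XY^\sharp$ and $YY$. We use \eqref{eq-product} and bound the product of the two factors other than $z$ in $L^2$. Corollary \ref{cor-gauss}(a) and \eqref{eq-Y} give, simultaneously for all $z$ with $\|\Pi z\|_2\le1$,
\[
\Gamma\sG_2[z]=\cO(M),\qquad\Gamma\sG_1[z]=\cO(M^{1/2}),\qquad\Gamma\sG_0[z]=\cO(M^{3/8}).
\]
We combine this with Lemma \ref{lem-nonlin} and with $\Gamma^{-1}M^{15/8}\le M^{-\frac1{16}+\epsilon}$ to obtain
\begin{equation}\label{eq-three}
D\sG(u)[-i\cN_{M'}(u)]=\lambda\big(\sG_2[-i\XX]+\sG_2[-i\Aop Y^\flat]+\sG_1[-i\XX]\big)+\cO(M^{-1/16}).
\end{equation}

\subsection{Cancellation of the triple bonds}

\begin{lemma}\label{lem-twist}
We have $\sR(u)=\cO(M^{-1/64})$.
\end{lemma}

\begin{proof}
Since $|g|\le\Gamma^{-1}$, the first term on the right of \eqref{eq-three} is $\Gamma^{-1}$ times a sum of boundedly many molecules of type $(2,3)$, with $L\sim M$ and $L'=M'$. The other two terms are real-linear in $Y^\flat$. In them, the coefficients of $Y^\flat_l$ and $\overline{Y^\flat_l}$ have the same form, with types $(2,2)$ and $(1,3)$. By Proposition \ref{prop-molecule}, all the single and double bonds together contribute
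\[
\cO(\Gamma^{-1}M)\,(1+\|Y^\flat\|_{\ell^1})=\cO(M^{-1/2}).
\]

Triple bonds occur only in $\sG_2[z]$, with $z=-i(\XX+\Aop Y^\flat)$. Write $n_i=n(k_i)$, and consider the three terms of \eqref{eq-DG} for a fixed $\mathbf k$ in the support of $g$. All the pairings are available, because $|k_i|_*\le M'$.
\begin{enumerate}
\item In $z_{k_1}\wick{\overline{X_{k_2}}X_{k_3}}$, there are two ways to pair both Gaussian factors with factors of $\XX_{k_1}$. The factor left over is $X_k$. The part $2(|X|^2-a_{M'})Y^\flat$ of $\Aop Y^\flat$ gives the same expression with $Y_k^\flat$ in place of $X_k$. Since $X_k+Y_k^\flat=u_k$, the total is $-2i\,n_2n_3\,u_k$.
\item In $\overline{z_{k_2}}X_{k_1}X_{k_3}$, there are again two pairings, both for $\XX$ and for the part $X^2\overline{Y^\flat}$ of $\Aop Y^\flat$. The conjugation reverses the sign, so the total is $+2i\,n_1n_3\,u_k$.
\item The last term is symmetric to the first and gives $-2i\,n_1n_2\,u_k$.
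\end{enumerate}
These are the twisted diagrams of Figure \ref{fig-twist}, and they share the coefficient $g(\mathbf k)$. We have
\[
n_2n_3-n_1n_3+n_1n_2=n_1n_2n_3\,\Omega,\qquad i\Omega g=m-\Gamma g.
\]
The triple bonds in \eqref{eq-three} therefore add up to
\begin{equation}\label{eq-sunset}
-2\lambda u_k\sum_{\mathbf k}m(\mathbf k)\,n_1n_2n_3+2\lambda u_k\sum_{\mathbf k}\Gamma g(\mathbf k)\,n_1n_2n_3.
\end{equation}
By Proposition \ref{prop-3vc}, the second sum is $O(M^{-\frac1{64}+3\epsilon})$. For the first sum, put $f=\chi n$ and $f'=\chi'n$. Since these functions are even, the sum equals
\[
(f*f*f-f'*f'*f')(k)=\big((f-f')*(f*f+f*f'+f'*f')\big)(k).
\]
At $k=0$ this is $S_\chi-S_{\chi'}$. By Lemma \ref{lem-cont}, it differs from that value by $O(M^{-\frac34+3\epsilon})$. As $u_k=\cO(1)$, the expression \eqref{eq-sunset} equals $-2\lambda(S_\chi-S_{\chi'})u_k+\cO(M^{-1/64})$. Its main term cancels the last term of \eqref{eq-R}.
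\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-static}]
Apply Proposition \ref{prop-transfer} to the bounds of Lemmas \ref{lem-cubic}, \ref{lem-nonlin} and \ref{lem-twist}.
\end{proof}

\section{Stage 3: Induction on scales}\label{sec-stage3}
In this section $u=u^N$ is the solution of \eqref{GAL}, and $L^p_t$ denotes $L^p([0,1])$. For dyadic $M\le N$, set
\[
E_M(t):=\int_0^t(\cN_N-\cN_M)(u(s))\diff s,\qquad\mathcal E_M:=\max_{|k|_*\le M^{1/4}}\big[(E_M)_k\big]_\gamma.
\]
The time derivative of $\sG(u)$ involves $\cN_N$, whereas Proposition \ref{prop-static} controls only $\cN_{M'}$. We bridge the gap by evaluating the corrector on a nearby path, from which $E_{M'}$ has been removed.

\begin{lemma}[One scale]\label{lem-step}
There is $M_0$, independent of $N$, with the following property. Let $\chi,\chi'$ be cutoffs at a scale $M\ge M_0$. There is an event, of probability $1-O_B(M^{-B})$ for every $B$, on which $\mathcal E_{M'}\le(M')^{-\kappa}$ implies
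\[
\max_{|k|_*\le M^{1/4}}\Big[\int_0^{\,\cdot}(\cN_\chi-\cN_{\chi'})(u(s))_k\diff s\Big]_\gamma\le M^{-2\kappa}.
\]
\end{lemma}

\begin{proof}
Let $p=2/(1-\gamma)$, and set
\[
\mathscr D:=\lambda^{-1}(\cN_\chi-\cN_{\chi'})(u)_k,\qquad\Theta:=M+\|\Pi u\|_{\ell^1}+\|\Pi(\omega u+\cN_{M'}(u))\|_{\ell^1}.
\]
We have $\omega\lesssim M^3$ on the range of $\Pi$. By \eqref{eq-diff}, \eqref{eq-mode} and Proposition \ref{prop-static}, the $L^q(\rho_N)$ norms of $\mathscr D$ and $\Theta$ are therefore $O(M^{C\epsilon})$ and $O(M^{5+C\epsilon})$, for every $q<\infty$.

By stationarity, $\E\|f(u)\|_{L^r_t}^q\le\|f\|_{L^q(\rho_N)}^q$ whenever $q\ge r$. Markov's inequality with large $q$ and a union bound over $k$ then give an event of the stated probability on which, for all $|k|_*\le M^{1/4}$,
\begin{equation}\label{eq-good}
\|\Gamma\sG(u)\|_{L^p_t}+\|\sR(u)\|_{L^p_t}\le M^{-\frac1{150}},\qquad\|\mathscr D\|_{L^p_t}\le M^\kappa,\qquad\|\Theta\|_{L^{2p}_t}\le M^6.
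\end{equation}
We work on this event and assume $\mathcal E_{M'}\le(M')^{-\kappa}$. Define $v:=\Pi(u+iE_{M'})$. By \eqref{GAL},
\[
\dot v=-i\Pi\big(\omega u+\cN_{M'}(u)\big).
\]
If $M'=N$, then $v=\Pi u$. Otherwise $M'=M^A$, and $C_1M\le(M')^{1/4}$ for large $M$. In both cases
\[
\sup_{0\le t\le1}\|v-\Pi u\|_{\ell^1}\lesssim M^{3-A\kappa}\le M^{-37}.
\]
Let $y(t)=\sG(v(t))$ and $r=(D\sG(v)-D\sG(u))[\dot v]$. We have $|g|\le1$, and the linear term of $\sG$ has coefficient $O(M^2)$. Hence
\[
|y-\sG(u)|+|r|\lesssim M^{-37}\Theta^2,
\]
which has $L^p_t$ norm $O(M^{-25})$. By \eqref{eq-hom},
\[
\dot y=\Gamma\sG(u)-\sF(u)+D\sG(u)[-i\cN_{M'}(u)]+r.
\]
Using \eqref{eq-diff} and \eqref{eq-R}, we arrive at the identity
\begin{equation}\label{eq-key}
\mathscr D=\Gamma\sG(u)+\sR(u)+r-\dot y.
\end{equation}
Since $1-\frac1p\ge\gamma$, H\"older's inequality and \eqref{eq-good} show that the primitive of the first three terms has seminorm $O(M^{-1/150})$.

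For the last term, \eqref{eq-good} and $\Gamma\ge M$ give $\|y\|_{L^p_t}\lesssim M^{-1}$, while \eqref{eq-key} gives $\|\dot y\|_{L^p_t}\lesssim M^\kappa$. We have $1-\gamma-\frac1p=50\kappa$. By the Gagliardo--Nirenberg inequality,
\[
[y]_\gamma\lesssim\|y\|_{L^p_t}^{50\kappa}\big(\|y\|_{L^p_t}+\|\dot y\|_{L^p_t}\big)^{1-50\kappa}\lesssim M^{-49\kappa}.
\]
As $2\kappa\le\frac1{200}$, the lemma follows once $M_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-average}]
We increase $M_0$ so that $\sum_{i\ge0}(2^iL)^{-2\kappa}\le L^{-\kappa}$ for all $L\ge M_0$. We may assume $M\ge M_0$, since the statement is otherwise trivial.

For each dyadic $L$ with $M\le L<N$, take the event of Lemma \ref{lem-step} for the pair $(P_{2L},P_L)$ at scale $L$. Take also the event for the pair $(P_M,\chi)$ at scale $M$. The intersection of all these events has probability $1-O_B(M^{-B})$. We claim that, on this intersection,
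\begin{equation}\label{eq-induct}
\mathcal E_L\le L^{-\kappa}\qquad\text{for all dyadic }L\in[M,N].
\end{equation}
We argue downward from $L=N$, where $\mathcal E_N=0$. Suppose that \eqref{eq-induct} holds at all scales above $L$. For each dyadic $L_1\in[L,N)$ we have $\min(L_1^A,N)>L$, so the hypothesis of Lemma \ref{lem-step} holds at scale $L_1$. Summing its conclusions gives
\[
\mathcal E_L\le\sum_{L\le L_1<N}L_1^{-2\kappa}\le L^{-\kappa}.
\]
This proves \eqref{eq-induct}. The lemma now applies to $(P_M,\chi)$ as well, and we conclude by writing $\cN_N-\cN_\chi=(\cN_N-\cN_M)+(\cN_M-\cN_\chi)$.
\end{proof}

\section{Proof of the main theorems}\label{sec-final}

\begin{proposition}[Tightness]\label{prop-tight}
For every $s<-\frac12$, the laws of $u^N$ are tight in $C(\R;H^s(\T^d))$.
\end{proposition}

\begin{proof}
By stationarity it is enough to work on $[0,1]$. Fix $|k|_*\le N$ and $\beta\ge1$. Let $M$ be the smallest dyadic number with $M\ge(\beta\jb k)^4$, and let $L=\min(M,N)$. By \eqref{GAL},
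\[
i\big(u_k^N(t)-u_k^N(0)\big)=\int_0^t\big(\omega u^N+\cN_L(u^N)\big)_k\diff s+(E_L)_k(t).
\]
The last term vanishes if $L=N$. Otherwise it is controlled by Proposition \ref{prop-average}. The integrand is $\lesssim\|P_Lu^N\|_{\ell^1}^3+L^3\|P_Lu^N\|_{\ell^1}$, so by \eqref{eq-mode} all its $L^q(\PP)$ norms are $O(M^7)$. Consequently
\begin{equation}\label{eq-holder}
\PP\big([u_k^N]_\gamma>M^8\big)\lesssim M^{-1}\le\beta^{-1}\jb k^{-4}.
\end{equation}
Outside this event, $u_k^N$ varies by at most $M^{-1}$ on intervals of length $M^{-12}$. At the $O(M^{12})$ points of a grid with this spacing, we apply \eqref{eq-mode} and Markov's inequality with an exponent much larger than $\epsilon^{-1}$. After increasing $C$, we obtain
\begin{equation}\label{eq-sup}
\PP\Big(\sup_{0\le t\le1}|u_k^N(t)|>2\beta\jb k^{-1+C\epsilon}\Big)\lesssim\beta^{-1}\jb k^{-4}.
\end{equation}
The right sides of \eqref{eq-holder} and \eqref{eq-sup} are summable in $k$. Moreover,
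\[
\sum_k(1+|k|)^{2s}\jb k^{-2+2C\epsilon}<\infty.
\]
For the MMT model this is automatic, and for the NLS we choose $\epsilon$ small in terms of $s$. By the Arzel\`a--Ascoli theorem, the paths that avoid the events in \eqref{eq-holder} and \eqref{eq-sup} for all $k$ form a compact subset of $C([0,1];H^s)$. This set does not depend on $N$, and it has probability $1-O(\beta^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-nls} and \ref{thm-mmt}]
Tightness is Proposition \ref{prop-tight}. Let $u$ be a limit in law along a subsequence. Time shifts and evaluation at a fixed time are continuous on $C(\R;H^s)$, which gives (1).

Fix a regularization. For large $R$, let $M\sim R^{d/3}$ be a scale at which $\chi_R$ is a cutoff for all large $N$. For a path $w\in C(\R;H^s)$, define
\[
I_R[w](t):=i\big(w(t)-w(0)\big)-\int_0^t\big(\omega w+\cN_{\chi_R}(w)\big)\diff s.
\]
For fixed $R$ and $k$, the map $w\mapsto I_R[w]_k$ is continuous with values in $C([0,1])$. The seminorm $[\,\cdot\,]_\gamma$ is lower semicontinuous. Hence
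\[
\mathcal C_R:=\Big\{w:\ \max_{|k|_*\le M^{1/4}}\big[I_R[w]_k\big]_\gamma\le2M^{-\kappa}\Big\}
\]
is closed. By \eqref{GAL} and Proposition \ref{prop-average}, $\PP(u^N\notin\mathcal C_R)\lesssim M^{-6}\lesssim R^{-2}$ for all large $N$. By the portmanteau theorem, the same bound holds for $u$. The Borel--Cantelli lemma shows that, almost surely, $u\in\mathcal C_R$ for all large $R$.

It remains to consider the modes with $|k|_*>M^{1/4}$. Since $u\in C([0,1];H^s)$, the quantity $\sup_{t\le1}|I_R[u]_k(t)|$ is bounded by a random constant times a fixed power of $M\jb k$. For these modes, this is at most a fixed power of $\jb k$. It follows that $I_R[u]\to0$ almost surely in $C([0,1];H^{-S})$, for $S$ large. By stationarity, the same holds for every integer time shift of $u$. Differentiating in time gives
\[
\cN_{\chi_R}(u)\longrightarrow i\partial_tu-\omega u\qquad\text{in }\mathcal D'(\R\times\T^d),\text{ almost surely}.
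\]
The limit does not involve the regularization, so this proves (2).

Next, $u\in\mathcal C_R$ implies $[u_k]_\gamma<\infty$ for $|k|_*\le M^{1/4}$, because the integral in $I_R[u]_k$ is a $C^1$ function of time. For the MMT model, this is (3) with $\gamma=\frac34$. For the NLS, the processes $u^N$ and $u$ do not depend on the parameters of Section \ref{subsec-param}. We may therefore let $\gamma\to1$ along a sequence, which gives (3).

Finally, let $\rho$ be any Gibbs measure. By tightness, a subsequence along which $\rho_N\to\rho$ has a further subsequence along which $u^N$ converges in law. We disintegrate the law of the limit with respect to $u(0)$. For $\rho$-almost every datum, the conditional law is supported on global solutions of \eqref{eq-limit} with that datum.
\end{proof}

\end{document}
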